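\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Projections of Frostman measures]{Sharp Integrability and Continuity of Projections of Frostman Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an $s$-Frostman measure on $\R^n$, and let $1\le m<s<n$. Apart from boundary cases, we find all pairs $(p,q)$ for which the $L^p$ norm of the projection of $\mu$ onto a random $m$-plane must have a finite $q$th moment. As a first application, almost every projection has a continuous density once $s>m+\sqrt m$. This replaces the condition $s>2m$ of Peres and Schlag, and is optimal when $m$ is a square. We compute the exact threshold for all $n$ and $m$; for projections onto planes in $\R^n$, $n\ge4$, it is $10/3$. As a second application, we obtain the sharp exponent, in every dimension and codimension, in the integrability theorem of D\k{a}browski, Orponen and Villa. For large $p$ the proof uses the Kakeya maximal inequality in $\R^{m+1}$, which follows from the recent proof of the local smoothing conjecture.
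\end{abstract}
\maketitle

\section{Introduction and statement of results}

Marstrand \cite{Mar} proved in 1954 that a planar Borel set of dimension greater than one has projections of positive length in almost every direction. Kaufman \cite{Kau} and Mattila \cite{Mat75} derived this from a statement about measures. Call a compactly supported measure $\mu$ on $\R^n$ \emph{$s$-Frostman} if $\mu(B(x,r))\le Cr^s$ for all balls. If $s>m$, then the orthogonal projection $\pi_V\mu$ has a density in $L^2(V)$ for almost every $V$ in the Grassmannian $G(n,m)$.

In prescribed directions nothing of the kind is true. Given countably many lines, Coen, Gillman, Keleti, King and Zhu \cite{CGKKZ} construct a compact set of full dimension which projects injectively onto a null subset of each of them. Their set is built from thin plates, turned in succession so as to be seen edge-on. We ask how much damage can be done in all directions at once. In other words, how regular must a typical projection of an $s$-Frostman measure be?

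Peres and Schlag \cite{PS} obtained from Sobolev embedding that almost every $\pi_V\mu$ lies in $L^p$ for $p<2m/(2m-s)$ if $s<2m$, and is continuous if $s>2m$. D\k{a}browski, Orponen and Villa \cite{DOV} proved that
\begin{equation}\label{eq:DOV}
\int_{G(n,m)}\|\pi_V\mu\|_p^p\,dV<\infty\qquad\text{for } 1\le p<2+\frac{s-m}{n-s},
\end{equation}
and that this is sharp for $m=n-1$. In the plane, Orponen showed that the Peres--Schlag exponent $2/(2-s)$ is sharp; see Vergara \cite{Ver}, who settled the endpoint. Very recently Yi \cite{Yi} characterized the finite mixed-norm exponents for projections onto lines in $\R^n$.

For $m\ge2$ Sobolev embedding is not the whole story. Hong, Liang and Shen \cite{HLS} used Kakeya maximal estimates to get continuous densities for $s>11/3$ when $(n,m)=(4,2)$. With the full Kakeya maximal conjecture their condition becomes $s>n-(n-m-1)/m$. This is $7/2$ for $(4,2)$, and is worse than $2m$ when $n$ is large.

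In this paper we answer the question for all $n$ and $m$. Throughout,
\[
1\le m<s<n,\qquad d=\lceil s\rceil,\qquad k=d-m,\qquad \theta=d-s\in[0,1).
\]
For $1<p\le\infty$, with dual exponent $p'$, put
\begin{equation}\label{eq:qpm}
q_+(p)=\min\Big\{(k+1)p',\ \frac{kp'}{\theta},\ \frac{k-1+\theta}{(\theta-1/p)_+}\Big\},
\qquad q_-(p)=\frac{s}{s-m/p'}.
\end{equation}
\emph{The first entry of the minimum is omitted when $s>n-1$}, and a fraction with denominator zero is $+\infty$. We set $\|\pi_V\mu\|_p=\infty$ if $\pi_V\mu$ has no density in $L^p(V)$.

\begin{theorem}\label{thm:main}
Let $1<p\le\infty$ and $0<q<\infty$.
\begin{enumerate}
\item[(i)] If $q_+(p)>\max\{q,q_-(p)\}$, then every $s$-Frostman measure $\mu$ on $\R^n$ satisfies
\[
\int_{G(n,m)}\|\pi_V\mu\|_p^q\,dV<\infty .
\]
If moreover $p=\infty$, then almost every $\pi_V\mu$ has a H\"older continuous density.
\item[(ii)] If $q_+(p)<q$, then this integral diverges for some $s$-Frostman measure.
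\item[(iii)] If $q_+(p)<q_-(p)$, then there is an $s$-Frostman measure $\mu$ such that $\|\pi_V\mu\|_p=\infty$ for every $V\in G(n,m)$.
\end{enumerate}
\end{theorem}

We do not decide the boundary case $q_+(p)=\max\{q,q_-(p)\}$. In view of \cite{Yi}, we claim no novelty when $m=1$ and $p<\infty$. The three entries of $q_+$ come from a single flat plate, a stack of parallel plates, and a fan of plates. The exponent $q_-$ appears when one uses enough small rotated copies of these to spoil every direction. Thus, as far as exponents are concerned, plates seen edge-on are the only obstruction.

The proof has one deep input, the Kakeya maximal inequality in dimension $l=m+1$:
\begin{equation}\label{eq:kakeya}
\|f^*_\delta\|_{L^l(S^{l-1})}\le C_\varepsilon\delta^{-\varepsilon}\|f\|_{L^l(\R^l)}\qquad(\varepsilon>0,\ 0<\delta<1).
\end{equation}
Here $f_\delta^*(e)$ is the supremum of the averages of $|f|$ over tubes of length $1$, radius $\delta$ and direction $e$. For $l=2$ this is due to C\'ordoba \cite{Cor}, and for $l=3$ it is proved in \cite{OAI3}. For every $l$ it follows from the local smoothing theorem of \cite{OAI}, of which \cite{Wan} is an exposition. Indeed, local smoothing implies the Bochner--Riesz conjecture \cite{Sog}, hence the restriction conjecture \cite{Tao}, hence \eqref{eq:kakeya} \cite[Chapter 22]{Mat15}. Since \cite{OAI3,OAI} are recent preprints, we record exactly what depends on them: only part (i), and only when $m\ge2$ and $p\ge q_+(p)$.

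Our first corollary gives the threshold for continuity. For $n\ge m+2$ let
\[
s_*(n,m)=m+\min_{2\le j\le n-m}\ \max\Big\{j-1,\ \frac{mj}{m+j-1},\ \frac mj\Big\},
\]
where the entry $m/j$ is omitted for $j=n-m$.

\begin{corollary}\label{cor:cont}
Let $n\ge m+2$. If $s>s_*(n,m)$, then almost every projection of an $s$-Frostman measure onto an $m$-plane has a continuous density. If $s<s_*(n,m)$, then there is an $s$-Frostman measure for which no such projection has a bounded density.

We always have $s_*(n,m)\le m+\sqrt m$, and $s_*(n,m)\ge m+\lfloor\sqrt m\rfloor$ if $n>m+\sqrt m$.
\end{corollary}

For example, $s_*(n,1)=2$, $s_*(n,2)=10/3$ and $s_*(n,3)=9/2$. It is conjectured in \cite{HLS} that typical projections of a set of dimension greater than $m+1$ have interior points. Since $s_*(n,m)>m+1$ for $m\ge2$, the analogous statement about continuous densities of Frostman measures is false.

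Next we give the sharp form of \eqref{eq:DOV}. This corollary does not depend on \eqref{eq:kakeya}.

\begin{corollary}\label{cor:diag}
Let $p_*=2+\min\{k,(s-m)/\theta\}$, where $k$ is omitted if $s>n-1$. Then $\int\|\pi_V\mu\|_p^p\,dV$ is finite for every $s$-Frostman measure if $1<p<p_*$, and infinite for some $s$-Frostman measure if $p_*<p<\infty$.
\end{corollary}

So the exponent in \eqref{eq:DOV} is sharp exactly when $s\ge n-1$. For smaller $s$ the true exponent does not depend on the ambient dimension. We also obtain the higher-dimensional form of the planar exponent $2/(2-s)$.

\begin{corollary}\label{cor:ae}
Let $1<p<\infty$. Almost every projection of an $s$-Frostman measure onto an $m$-plane lies in $L^p$ if
\[
p'>\frac ms+\max\Big\{\frac1{k+1},\ \frac{s-(1-\theta)m}{ks}\Big\},
\]
where $1/(k+1)$ is omitted if $s>n-1$. Under the opposite strict inequality it can happen that no projection lies in $L^p$. For $m=n-1$ the critical exponent is $p=1+\frac{s}{(n-1)(n-s)}$.
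\end{corollary}

Finally, bounded densities give a slicing theorem with no exceptional slices.

\begin{corollary}\label{cor:slices}
Let $n\ge m+2$, and let $\Gamma\subset\R^n$ be a compact Ahlfors $s$-regular set with $s>s_*(n,m)$. Then $\sup_{x\in V}\mathcal H^{s-m}(\Gamma\cap\pi_V^{-1}(x))<\infty$ for almost every $V\in G(n,m)$.
\end{corollary}

The proof of part (i) has two steps. First we estimate the moments of projections onto $(m+1)$-planes $W$. As in the work of Drury \cite{Dru} and Christ \cite{Chr}, a moment counts nearly degenerate simplices. Such simplices remain nearly degenerate under an independent projection to $\R^{\lceil s\rceil}$, and in that dimension an $L^2$--$L^\infty$ argument in the spirit of \cite{DOV} loses nothing.

Then we integrate along lines to pass from $W$ to $V\subset W$. This device is due to Bourgain \cite{Bou} (see also \cite{Obe}) and was applied to projections in \cite{HLS}. We combine it with a high--low frequency splitting as in \cite{GSW}. The difficulty is that \eqref{eq:kakeya} is an $L^{m+1}$ estimate, while near the threshold $s_*$ only about $\sqrt m$ moments of $\pi_W\mu$ are available. We get around this by sorting the mass near each fibre according to the size of the cubes in which it concentrates. The moment estimate, rescaled to those cubes, gains exactly what \eqref{eq:kakeya} loses.

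Section \ref{sec:cor} deduces the corollaries from Theorem \ref{thm:main}. Section \ref{sec:ex} contains the constructions for parts (ii) and (iii). The two steps of part (i) occupy Sections \ref{sec:mom} and \ref{sec:norm}.

We write $\Pp$ and $\E$ for probability and expectation with respect to invariant probability measures, and $X^{(\rho)}$ for the $\rho$-neighbourhood of $X$. The metric on $G(n,m)$ is $\|\pi_V-\pi_{V'}\|$. Lebesgue measure of the appropriate dimension is $|\cdot|$, and $\|\nu\|$ is the total mass of $\nu$. Implicit constants may depend on dimensions and exponents, but never on scales.

\section{Proofs of the corollaries}\label{sec:cor}

\subsection{Continuous densities and slices}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Put $u=s-m$ and $\Phi(u)=q_+(\infty)-1$. Since $q_-(\infty)=1+m/u$, part (i) of Theorem \ref{thm:main} applies if $u\Phi(u)>m$, and part (iii) applies if $u\Phi(u)<m$. We have $\Phi(u)=0$ for $u<1$, $\Phi(1)=1$, and
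\[
\Phi(u)=\min\Big\{k,\frac{k-1}{k-u}\Big\}\qquad(u>1,\ k=\lceil u\rceil),
\]
with the entry $k$ omitted if $k=n-m$. On $[1,n-m)$ this function is continuous, nondecreasing and unbounded. Hence there is a unique $u_*\in[1,n-m)$ with $u_*\Phi(u_*)=m$, and the threshold is $m+u_*$.

Let $u_j$ be the $j$th maximum in the definition of $s_*$, and let $1<u<n-m$. The inequality $u\Phi(u)>m$ is equivalent to $u>u_k$. If $u>u_j$ for some other $j$, then $j<k$, and again $u\Phi(u)\ge uj>m$. So $u_*=\min_ju_j$. Finally, $\Phi(u)\ge u$ on $[1,n-m)$, with equality at the integers. This gives both bounds on $s_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slices}]
Let $\mu=\mathcal H^s|_\Gamma$, and take $V$ with $\|\pi_V\mu\|_\infty<\infty$. If $\Gamma\cap\pi_V^{-1}(x)$ contains $N$ points at mutual distances greater than $2\delta$, then
\[
N\delta^s\lesssim\pi_V\mu(B(x,\delta))\lesssim\delta^m\|\pi_V\mu\|_\infty .
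\]
A maximal such set gives a cover of the slice by balls of radius $2\delta$. Letting $\delta\to0$, we see that the slice has $\mathcal H^{s-m}$ measure $\lesssim\|\pi_V\mu\|_\infty$.
\end{proof}

\subsection{Finite exponents}

\begin{proof}[Proof of Corollary \ref{cor:diag}]
We always have $q_-(p)<p$. The first entry of $q_+(p)$ exceeds $p$ exactly when $p<k+2$. Each of the other two exceeds $p$ exactly when $p<1+k/\theta=2+(s-m)/\theta$. The same holds with the inequalities reversed. Apply Theorem \ref{thm:main} with $q=p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
The three entries of $q_+(p)$ exceed $q_-(p)$ exactly when $p'-m/s$ exceeds, respectively,
\[
\frac1{k+1},\qquad\frac\theta k,\qquad\frac{s-(1-\theta)m}{ks},
\]
and likewise with the inequalities reversed. The third number is larger than the second, since $s>m$. Apply parts (i) and (iii) of Theorem \ref{thm:main}. For $m=n-1$ the condition reads $p'>1+\theta m/s$.
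\end{proof}

\section{The counterexamples}\label{sec:ex}

\subsection{Plates, stacks and fans}

Write $q_+(p)=a/b$, where $(a,b)$ is one of the pairs
\[
(k+1,\ 1/p'),\qquad(k,\ \theta/p'),\qquad(k-1+\theta,\ \theta-1/p),
\]
corresponding to an entry which attains the minimum in \eqref{eq:qpm}. This minimum is finite, so $a,b>0$.

\begin{lemma}\label{lem:block}
For every small $\rho>0$ there are a probability measure $\omega$ on $[0,4]^n$ with $\omega(B(x,r))\lesssim r^s$, and a set $\Sigma\subset G(n,m)$, such that
\[
\Pp(\Sigma^{(\rho)})\gtrsim\rho^a,\qquad \|\pi_V\omega\|_p\gtrsim\rho^{-b}\quad\text{for all }V\in\Sigma^{(2\rho)}.
\]
\end{lemma}

\begin{proof}
We use two simple facts. First, a measure which gives mass $M$ to a set of volume $A$ has $L^p$ norm at least $MA^{-1/p'}$. Second, suppose $V_0$ contains a vector $v$ with $|v|\approx1$ such that $v\cdot x$ varies by $O(\rho)$ on a set $X\subset[0,4]^n$. Then $|\pi_VX|\lesssim\rho$ for all $V$ within $2\rho$ of $V_0$.

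For $t\in\{d,d+1\}$ with $t\le n$, consider the chart of $G(n,m)$ which consists of graphs over the coordinates $1,\dots,m-1,t$, with all matrix entries in $[-2,2]$. Each $V$ in this chart contains a unique vector $v$ with $v_1=\dots=v_{m-1}=0$ and $v_t=1$. The other entries of $v$ are among the chart coordinates. We view $\R^d$ as $\R^d\times\{0\}\subset\R^n$.

\emph{The plate.} For the first pair we have $d<n$. Let $\omega$ be Lebesgue measure on $[0,1]^d$. In the chart with $t=d+1$, define $\Sigma$ by the $k+1$ equations $v_m=\dots=v_d=0$. For $V\in\Sigma^{(2\rho)}$, all the mass projects into a set of volume $O(\rho)$.

\emph{The stack.} For the other two pairs we have $\theta>0$. Let $J=\lceil\rho^{\theta-1}\rceil$ and $I_i=[i/J,i/J+\rho]$ for $0\le i<J$. The uniform probability measure on $\bigcup I_i$ gives an interval of length $r\le1$ mass $\lesssim\min\{r\rho^{-\theta},r+1/J\}\lesssim r^{1-\theta}$. Hence the uniform probability measure $\omega$ on $[1,2]^{d-1}\times\bigcup I_i$ satisfies the required ball condition. In the chart with $t=d$, define $\Sigma$ by the $k$ equations $v_m=\dots=v_{d-1}=0$. For $V\in\Sigma^{(2\rho)}$, all the mass projects into a set of volume $\lesssim J\rho\approx\rho^\theta$. This handles the second pair.

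\emph{The fan.} For the third pair, let $\omega$ be the image of the stack under the bi-Lipschitz map which replaces $x_d$ by $x_{d-1}x_d$. On the $i$th plate we now have $|x_d-(i/J)x_{d-1}|\le2\rho$. In the chart with $t=d$, let $\Sigma$ be the union over $i$ of the sets
\[
\{v_m=\dots=v_{d-2}=0,\ v_{d-1}=-i/J\}.
\]
These have codimension $k$ and are $\gtrsim1/J\gg\rho$ apart, so $\Pp(\Sigma^{(\rho)})\gtrsim J\rho^k\approx\rho^{k-1+\theta}$. For $V\in\Sigma^{(2\rho)}$, one of the plates, of mass $1/J$, projects into a set of volume $O(\rho)$. Thus $\|\pi_V\omega\|_p\gtrsim\rho^{1-\theta-1/p'}=\rho^{-(\theta-1/p)}$.
\end{proof}

\subsection{Spoiling every direction}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts (ii) and (iii)]
If $q>a/b$, the measures $\omega=\omega_\rho$ of Lemma \ref{lem:block} satisfy $\E\|\pi_V\omega_\rho\|_p^q\gtrsim\rho^{a-bq}\to\infty$. So $\mu=\sum_j2^{-j}\omega_{\rho_j}$ proves (ii), provided $\rho_j\to0$ fast enough.

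For (iii), take $M=\lceil C\rho^{-a}\log(1/\rho)\rceil$ independent random rotations $g_i$. A given subspace avoids all the sets $g_i\Sigma^{(\rho)}$ with probability at most $\exp(-cM\rho^a)$. The Grassmannian has a $\rho$-net of size $O(\rho^{-m(n-m)})$. So for large $C$ we can fix the rotations in such a way that the sets $g_i\Sigma^{(2\rho)}$ cover $G(n,m)$.

Choose $r\approx M^{-1/s}$ and $r$-separated points $z_1,\dots,z_M$ in a fixed compact Ahlfors $s$-regular subset of $\R^n$. Let $\mu_\rho$ be the sum of the images of $r^s\omega_\rho$ under the maps $x\mapsto z_i+rg_ix$. A ball of radius $t$ meets $O(1+(t/r)^s)$ of these pieces. Hence the $\mu_\rho$ are $s$-Frostman, with uniformly bounded constants and supports. Given $V$, choose $i$ with $V\in g_i\Sigma^{(2\rho)}$. The $i$th piece alone shows that
\[
\|\pi_V\mu_\rho\|_p\gtrsim r^{s-m/p'}\rho^{-b}\approx M^{-1/q_-(p)}\rho^{-b}.
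\]
If $a/b<q_-(p)$, this tends to infinity as $\rho\to0$, uniformly in $V$. Take $\mu=\sum_j2^{-j}\mu_{\rho_j}$ with $\rho_j\to0$ fast enough.
\end{proof}

\section{Moments of projections onto $(m+1)$-planes}\label{sec:mom}

From now on $l=m+1$, so that $d-l=k-1\ge0$. Scales $\delta$ are powers of two, and $L=2+|\log\delta|$. We write $A\lessapprox B$ if $A\le C_\varepsilon\delta^{-\varepsilon}B$ for every $\varepsilon>0$. A measure $\mu$ is \emph{normalized} if it is carried by $[0,1)^n$ and $\mu(B(x,r))\le r^s$ for all balls. For a subspace $W$ and $y\in W$ we put
\[
\mu_{W,\delta}(y)=\delta^{-\dim W}\mu\{z:|\pi_Wz-y|\le\delta\}.
\]

\begin{definition}
A pair $(q,\tau)$ with $q\ge1$ and $0\le\tau\le1$ is \emph{admissible} if $\theta(q-1)\le k-1+\tau$ and, in case $d<n$, also $q\le k+1+\tau$.
\end{definition}

If $s<l$, then $k=1$ and $\theta=l-s$. So every admissible pair satisfies
\begin{equation}\label{eq:adm}
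(q-1)(s-l)+\tau\ge0 .
\end{equation}
The goal of this section is the following estimate. Its uniformity in $\mu$ will allow us to rescale it.

\begin{proposition}\label{prop:mom}
Let $(q,\tau)$ be admissible, and let $W$ be uniformly distributed in $G(n,l)$. Then, uniformly over normalized measures $\mu$ and scales $\delta\le4$,
\[
\E\int_W\mu_{W,\delta}^q\lessapprox\delta^{-\tau}\|\mu\|.
\]
\end{proposition}

\subsection{Simplices and boxes}

\begin{lemma}\label{lem:simplex}
Let $x_0,\dots,x_j\in\R^n$, and let $d_i$ be the distance from $x_i$ to the affine span of $x_0,\dots,x_{i-1}$. If $W$ is uniformly distributed in $G(n,N)$, where $1\le N\le n$, then
\[
\Pp\big(|\pi_W(x_i-x_0)|\le2\delta\text{ for }1\le i\le j\big)\lesssim\prod_{i=1}^j\Big(\frac{\delta}{\max\{\delta,d_i\}}\Big)^N.
\]
\end{lemma}

\begin{proof}
Realize $W$ as the row space of a standard Gaussian $N\times n$ matrix $T$. By rotation invariance $W$ is independent of $\|T\|$, and $|Tv|\le\|T\|\,|\pi_Wv|$. So the probability is at most $\Pp(\|T\|\le1)^{-1}$ times the probability that $|T(x_i-x_0)|\le2\delta$ for all $i$. Conditionally on its predecessors, $T(x_i-x_0)$ is Gaussian with covariance $d_i^2I$. The bound follows.
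\end{proof}

\begin{lemma}\label{lem:box}
Let $\delta\le1$, and let $\nu$ be a finite measure on $\R^d$ with $\nu(B(x,r))\le Ar^s$ for $r\ge\delta$. Let $R=\prod_{i=1}^d[-r_i,r_i]$, where $\delta\le r_i\lesssim1$. Then for $q\ge2$,
\[
\int_{O(d)}\int_{\R^d}\Big(\frac{\nu(z+gR)}{|R|}\Big)^qdz\,dg\lessapprox A^{q-1}\|\nu\|\max_{\delta\le\rho\le1}\ \rho^{-\theta(q-1)}\prod_{i=1}^d\min\Big\{1,\frac\rho{r_i}\Big\}.
\]
\end{lemma}

\begin{proof}
Fix a Schwartz function $K\ge\one_{[-1,1]^d}$ with Fourier support in the unit ball. Let $D=\operatorname{diag}(r_i)$ and $K_g(z)=(\det D)^{-1}K(D^{-1}g^{-1}z)$. Then $\nu(z+gR)/|R|\le\nu*K_g(z)$, and $\widehat{K_g}$ vanishes for $|\xi|>1/\delta$.

A Littlewood--Paley decomposition gives $\nu*K_g=\sum_\rho\nu_\rho*K_g$, summed over dyadic $\rho\in[\delta,1]$. Here $\widehat{\nu_\rho}$ is supported in $|\xi|\approx1/\rho$, or in $|\xi|\lesssim1$ if $\rho=1$. We have $\|\nu_\rho\|_1\lesssim\|\nu\|$ and $\|\nu_\rho\|_\infty\lesssim A\rho^{-\theta}$, and hence $\|\nu_\rho\|_2^2\lesssim A\rho^{-\theta}\|\nu\|$. On the support of $\widehat{\nu_\rho}$,
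\[
\int_{O(d)}|\widehat{K_g}(\xi)|^2\,dg\lesssim\prod_{i=1}^d\min\{1,\rho/r_i\}.
\]
This is trivial for $\rho=1$. For $\rho<1$, the left side is bounded by a constant times the measure of the set of unit vectors $w$ with $|w_i|\lesssim\rho/r_i$ for all $i$. The cone joining this set to the origin lies in a box with sides $O(\min\{1,\rho/r_i\})$, which gives the bound.

Now use $\|\nu_\rho*K_g\|_q^q\lesssim\|\nu_\rho\|_\infty^{q-2}\|\nu_\rho*K_g\|_2^2$, integrate in $g$ with Plancherel's theorem, and sum over the $O(L)$ values of $\rho$.
\end{proof}

\subsection{Two easy cases of Proposition \ref{prop:mom}}

The proposition is trivial for $\delta\ge1$, so let $\delta<1$. If $q\le2$, then Fubini's theorem, Jensen's inequality and Lemma \ref{lem:simplex} give
\begin{align*}
\E\int_W\mu_{W,\delta}^q&\lesssim\int\big(\E\,\mu_{W,2\delta}(\pi_Wx)\big)^{q-1}d\mu(x)\\
&\lesssim\int\Big(\int\frac{d\mu(x')}{\max\{\delta,|x-x'|\}^l}\Big)^{q-1}d\mu(x)\lessapprox\delta^{-(q-1)(l-s)_+}\|\mu\|.
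\end{align*}
This suffices, by \eqref{eq:adm}.

Next let $q>2$ and $d=n$. Put $R=[-2\sqrt n,2\sqrt n]^{k-1}\times[-\delta,\delta]^l$ and $W=g(\{0\}\times\R^l)$. Then $\mu_{W,\delta}(y)\lesssim\mu(y+w+gR)/|R|$ for $y\in W$ and $w$ in the unit ball of $W^\perp$. Lemma \ref{lem:box} therefore gives the bound $\|\mu\|\max_\rho\rho^{k-1-\theta(q-1)}\le\delta^{-\tau}\|\mu\|$.

\subsection{The main case: $q>2$ and $d<n$}

Write $q=j+1+\beta$ with $j\ge1$ an integer and $0<\beta\le1$. Since $q\le k+2$, we have $j\le k\le d-1$.

\emph{Step 1: reduction to simplices.} For a tuple $(x_0,\dots,x_{j+1})$ in $[0,1)^n$, let $A_i$ be the affine span of $x_0,\dots,x_i$. Call the tuple \emph{ordered} if, for each $i\ge1$, no point of the tuple is farther from $A_{i-1}$ than $x_i$ is. Every tuple has an ordered permutation. The \emph{type} of an ordered tuple is $(r_1,\dots,r_{j+1})$, where $r_i$ is the least power of two which is at least $\max\{\delta,\dist(x_i,A_{i-1})\}$. The $r_i$ are nonincreasing, and there are $O(L^{j+1})$ types. We put $r_i=r_{j+1}$ for $i>j+1$.

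For a given type and $\mathbf x=(x_0,\dots,x_j)$, let $Y(\mathbf x)$ be the set of points $x_{j+1}$ which complete $\mathbf x$ to an ordered tuple of that type. For any Borel set $P$,
\[
\mu(P)^{j+2}\le(j+2)!\sum_{\text{types}}\int_{P^{j+1}}\mu(Y(\mathbf x)\cap P)\,d\mu^{j+1}(\mathbf x).
\]
Since $\mu(Y\cap P)\le\mu(Y\cap P)^\beta\mu(P)^{1-\beta}$, it follows that
\[
\mu(P)^q\lesssim\sum_{\text{types}}\int_{P^{j+1}}\mu(Y(\mathbf x)\cap P)^\beta\,d\mu^{j+1}(\mathbf x).
\]
Take $P=\{z:|\pi_Wz-y|\le\delta\}$ and integrate over $y\in W$. This yields
\[
\int_W\mu_{W,\delta}^q\lesssim\delta^{-l(j+\beta)}\sum_{\text{types}}\int\one_{\mathcal A}\,M^\beta\,d\mu^{j+1}(\mathbf x),
\]
where $\mathcal A$ is the event that $|\pi_W(x_i-x_0)|\le2\delta$ for all $i\le j$, and
\[
M=\mu\{x'\in Y(\mathbf x):|\pi_W(x'-x_0)|\le2\delta\}.
\]
By H\"older's inequality, $\E(\one_{\mathcal A}M^\beta)\le\Pp(\mathcal A)^{1-\beta}\,\E(\one_{\mathcal A}M)^\beta$. We apply Lemma \ref{lem:simplex} to $j+1$ points in the first factor and to $j+2$ points in the second. The result is
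\begin{equation}\label{eq:toJ}
\E\int_W\mu_{W,\delta}^q\lesssim\sum_{\text{types}}\big(r_1\cdots r_j\,r_{j+1}^\beta\big)^{-l}J,\qquad J=\int\mu(Y(\mathbf x))^\beta\,d\mu^{j+1}(\mathbf x).
\end{equation}
Fix a type from now on.

\emph{Step 2: projection to $\R^d$.} Let $U:\R^n\to\R^d$ consist of the first $d$ rows of a random orthogonal matrix. By Lemma \ref{lem:simplex} and $s\le d$,
\[
\E\,\mu\{x':|U(x-x')|\le\rho\}\lesssim L\rho^s\qquad(x\in[0,1)^n,\ \delta\le\rho\le1).
\]
Let $G_U$ be the set of $x$ for which $\mu\{x':|U(x-x')|\le\rho\}\le C_0L^2\rho^s$ for all dyadic $\rho\in[\delta,1]$. If $C_0$ is large, Markov's inequality gives $\Pp(x\notin G_U)\le1/(2j+6)$ for every $x$. So for fixed $\mathbf x$, with probability at least $1/2$, all of $x_0,\dots,x_j$ and at least half of the mass of $Y(\mathbf x)$ lie in $G_U$. By Fubini's theorem we can fix $U$ such that
\begin{equation}\label{eq:good}
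J\lesssim\int_{G_U^{j+1}}\mu(Y(\mathbf x)\cap G_U)^\beta\,d\mu^{j+1}(\mathbf x).
\end{equation}
The image $\nu$ of $\mu|_{G_U}$ under $U$ satisfies the hypothesis of Lemma \ref{lem:box} with $A\lesssim L^2$.

\emph{Step 3: from simplices to boxes.} Suppose $Y(\mathbf x)\ne\emptyset$, and let $X=\{x_0,\dots,x_j\}\cup Y(\mathbf x)$. Choose an orthonormal basis $(e_i)$ with $A_i-x_0\subset\operatorname{span}(e_1,\dots,e_i)$ for $i\le j$. By the ordering, $|(x-x_0)\cdot e_i|\le r_i$ for all $x\in X$ and all $i\le n$. So $X$ lies in an ellipsoid centred at $x_0$ with semiaxes $\sqrt n\,r_i$. Composition with $U$ does not increase singular values. Hence, for some $g_0\in O(d)$,
\[
UX\subset Ux_0+\sqrt n\,g_0R,\qquad R=\prod_{i=1}^d[-r_i,r_i].
\]

Let $S$ be a skew-symmetric matrix with $|S_{ii'}|\le c\,r_{i'}/r_i$ for $i<i'$, where $c$ is a small constant. With $D=\operatorname{diag}(r_i)$, the matrix $D^{-1}SD$ has bounded entries, so $e^{-S}R$ lies in a bounded dilate of $R$. Thus, for a suitable constant $C$, we have $UX\subset z+CgR$ whenever $g=g_0e^S$ and $z\in Ux_0+g_0R$. These pairs $(g,z)$ form a set of measure
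\[
\gtrsim|R|\prod_{i<i'\le d}\frac{r_{i'}}{r_i}=|R|\prod_{i=1}^dr_i^{-(d+1-2i)}.
\]
For each of them, $z+CgR$ contains $Ux_0,\dots,Ux_j$ and has $\nu$-measure at least $\mu(Y(\mathbf x)\cap G_U)$. Inserting this into \eqref{eq:good} and integrating in $\mathbf x$ first, we get
\begin{equation}\label{eq:Jbox}
J\lesssim|R|^{-1}\prod_{i=1}^dr_i^{d+1-2i}\int_{O(d)}\int_{\R^d}\nu(z+CgR)^q\,dz\,dg .
\end{equation}

\emph{Step 4: the exponents.} Apply Lemma \ref{lem:box} to \eqref{eq:Jbox}, and note that $\sum_{i=j+1}^d(d+1-2i)=-j(d-j)$. The term of \eqref{eq:toJ} belonging to our type is then $\lessapprox\|\mu\|\max_\rho\rho^{-\theta(q-1)}\Pi(\rho)$, where
\[
\Pi(\rho)=r_{j+1}^{(k-1-j)\beta}\ \prod_{i=1}^jr_i^{\beta+(k-j)+2(j-i)}\ \prod_{i=1}^{j+1}\min\{1,\rho/r_i\}.
\]
For $t\ge0$ and $r\lesssim1$ we have $r^t\min\{1,\rho/r\}\lesssim\rho^{\min\{t,1\}}$. For $i\le j$ the exponent of $r_i$ is at least $1$, unless $i=j=k$, when it is $\beta$. There are three cases.
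\begin{itemize}
\item If $j\le k-2$, then $\Pi(\rho)\lesssim\rho^{j+\beta}=\rho^{q-1}$, and the maximum is $O(1)$.
\item If $j=k-1$, then $\rho^{-\theta(q-1)}\Pi(\rho)\lesssim\rho^{k-1-\theta(q-1)}\le\delta^{-\tau}$.
\item If $j=k$, then $\beta=q-k-1\le\tau$ and $\Pi(\rho)\lesssim\delta^{-\beta}\rho^{k-1+\beta}$. Hence $\rho^{-\theta(q-1)}\Pi(\rho)\lesssim\delta^{-\beta}\rho^{\beta-\tau}\le\delta^{-\tau}$.
\end{itemize}
Summing over the types completes the proof of Proposition \ref{prop:mom}.\qed

\section{Norm computations for $\pi_V\mu$}\label{sec:norm}

In this section we prove Theorem \ref{thm:main}(i). We may assume that $\mu$ is normalized.

Choose $V\in G(n,m)$ uniformly, then a unit vector $e\in V^\perp$ uniformly, and put $W=V\oplus\R e$. By invariance, we get the same distribution by choosing first $W\in G(n,l)$, then a unit vector $e\in W$, and putting $V=W\cap e^\perp$. We write $\E_V$ and $\E_W$ for the average over $e$ with $V$, respectively $W$, held fixed, and similarly for $\Pp_V$ and $\Pp_W$. All sets below are Borel or analytic, and so are measurable.

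For a function $f$ on $W$ and $x\in V$, let $X_ef(x)=\int f(x+te)\,dt$. Let $F$ be a Borel subset of a fixed ball in $W$. Applying \eqref{eq:kakeya} to the indicator function of $F^{(\delta)}$ gives
\begin{equation}\label{eq:kakset}
\E_W\sup_{x\in V}\big(X_e\one_F(x)\big)^l\lessapprox|F^{(\delta)}|.
\end{equation}
This is the only form in which we use \eqref{eq:kakeya}.

\subsection{Sorting the mass near a fibre}

Fix $\delta<1$, and let $\mathcal D$ be the family of dyadic subcubes of $[0,1)^n$ with side in $[\delta,1]$. For $x\in V$ let
\[
\nu=\nu^{V,x}=\delta^{-m}\mu|_{\{z:\,|\pi_Vz-x|\le\delta\}},\qquad\text{so that }\|\nu\|=\mu_{V,\delta}(x).
\]
We decompose $\nu$ greedily. Put $\nu^1=\nu$. As long as $\nu^i\ne0$, let $Q_i\in\mathcal D$ maximize $\nu^i(Q)/\side(Q)$, with ties broken by a fixed ordering of $\mathcal D$. Call the maximum $h_i$, and put $\nu^{i+1}=\nu^i-\nu^i|_{Q_i}$. No cube is chosen twice, so the process stops. The numbers $h_i$ are nonincreasing, and $h_1\lesssim\delta^{-l}$.

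For powers of two $r$ and $h$, let $\nu_{r,h}$ be the sum of those $\nu^i|_{Q_i}$ for which $\side(Q_i)=r$ and $h\le h_i<2h$. Then $\nu=\sum\nu_{r,h}$, and:
\begin{enumerate}
\item[(a)] the measure $\sum_{h'\le h}\sum_r\nu_{r,h'}$ gives each $Q\in\mathcal D$ mass at most $2h\side(Q)$;
\item[(b)] if $Q\in\mathcal D$ has side $r$, then $\nu_{r,h}(Q)$ is zero or at least $hr$.
\end{enumerate}
Property (a) holds because the measure in question, if nonzero, is the first $\nu^i$ with $h_i<2h$. In particular,
\begin{equation}\label{eq:mass}
hr\le\|\nu_{r,h}\|\le2h\qquad\text{whenever }\nu_{r,h}\ne0 .
\end{equation}

For a measure $\sigma\le\nu$ put $g_\sigma(t)=\delta^{-1}\sigma\{z:|z\cdot e-t|\le\delta\}$, so that $\int g_\sigma=2\|\sigma\|$. Any two points $z,z'$ in the support of $\nu$ satisfy $|\pi_V(z-z')|\le2\delta$. Therefore $\Pp_V(|(z-z')\cdot e|\le2\delta)\lesssim\delta/\max\{\delta,|z-z'|\}$. If $\sigma(Q)\le2h\side(Q)$ for all $Q\in\mathcal D$, it follows that
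\begin{equation}\label{eq:energy}
\E_V\int g_\sigma^2\lesssim\iint\frac{d\sigma(z)\,d\sigma(z')}{\max\{\delta,|z-z'|\}}\lesssim Lh\|\sigma\|.
\end{equation}

Let $c_0=1/(\sqrt n+2)$, and define
\[
F_W=F_W(r,h)=\big\{y\in W:(\mu|_Q)_{W,2\delta}(y)\ge2^{-l}c_0h\text{ for some }Q\in\mathcal D\text{ of side }r\big\}.
\]
This set depends on $W$, but not on $V$ or $x$. The next lemma says that it is small, and yet has long intersections with the relevant lines.

\begin{lemma}\label{lem:F}
If $(q,\tau)$ is admissible, then
\begin{equation}\label{eq:Fsmall}
\E|F_W^{(\delta)}|\lessapprox\delta^{-\tau}h^{-q}r^{(q-1)(s-l)+\tau}.
\end{equation}
Moreover, there is $c_1>0$ such that, for every $V$ and every $x\in V$,
\begin{equation}\label{eq:Flong}
\Pp_V\Big(X_e\one_{F_W}(x)\ge\frac{c_1\|\nu_{r,h}\|}{Lh}\Big)\ge\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
At each point of $F_W^{(\delta)}$ we have $(\mu|_Q)_{W,4\delta}\gtrsim h$ for some $Q$ of side $r$. The image of $r^{-s}\mu|_Q$ under the homothety from $Q$ onto $[0,1)^n$ is normalized. Proposition \ref{prop:mom}, at scale $4\delta/r$, gives
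\[
\E\int_W(\mu|_Q)_{W,4\delta}^q\lessapprox r^{q(s-l)+l}\,(r/\delta)^\tau\,r^{-s}\mu(Q).
\]
Summing over $Q$ and using Chebyshev's inequality, we obtain \eqref{eq:Fsmall}.

For \eqref{eq:Flong} we may assume that $\sigma=\nu_{r,h}$ is nonzero. Let $T=\{t:x+te\in F_W\}$, and let $Q$ have side $r$ and $\sigma(Q)>0$. Since $g_{\sigma|_Q}(t)\le2^l(\mu|_Q)_{W,2\delta}(x+te)$, we have $g_{\sigma|_Q}<c_0h$ outside $T$. This function is supported in an interval of length $r/c_0$. So by (b), its integral outside $T$ is at most $hr\le\sigma(Q)$, which is half of its total integral. Summing over $Q$ gives $\int_Tg_\sigma\ge\|\sigma\|$, and hence $|T|\ge\|\sigma\|^2/\int g_\sigma^2$. Now apply (a), \eqref{eq:energy} and Markov's inequality.
\end{proof}

\subsection{Counting heavy fibres}

For a power of two $\lambda$, and a scale $\Delta\in[4\delta,1]$, let
\[
H_V=\{x\in V:\lambda\le\|\nu^{V,x}_{r,h}\|<2\lambda\},\qquad H_V'=\{x\in H_V:\mu_{V,\Delta}(x)\le\lambda/L^2\}.
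\]
By \eqref{eq:mass} these sets are empty unless $r/2\le\lambda/h\le2$, which we assume from now on. For given $r$ and $h$, this leaves $O(L)$ values of $\lambda$.

\begin{proposition}\label{prop:heavy}
Let $(q,\tau)$ be admissible, let $\chi=q(s-m)+m\tau-s$, and let $\delta$ be small. Then
\begin{align}
\Pp(H_V\ne\emptyset)&\lessapprox\lambda^{-q}(\lambda/h)^\chi&&\text{if }\tau=0,\label{eq:heavy0}\\
\E|H_V'|^\tau&\lessapprox(\Delta/\delta)\,\lambda^{-q}(\lambda/h)^\chi&&\text{if }\tau>0.\label{eq:heavy1}
\end{align}
The case $\tau=1$ does not use \eqref{eq:kakeya}.
\end{proposition}

\begin{proof}
Put $\gamma=\lambda/h$, and let
\[
Z=\{x\in H_V:X_e\one_{F_W}(x)\ge c_1\gamma/L\},\qquad Z'=Z\cap H_V'.
\]
First hold $V$ fixed. By \eqref{eq:Flong}, each point of $H_V$ belongs to $Z$ with probability at least $1/2$. Also, $|Z'|^\tau\ge|Z'|\,|H_V'|^{\tau-1}$ when $\tau>0$ and $|H_V'|>0$. Therefore
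\begin{equation}\label{eq:HZ}
\Pp(H_V\ne\emptyset)\le2\Pp(Z\ne\emptyset),\qquad\E|H_V'|^\tau\le2\,\E|Z'|^\tau\quad(\tau>0).
\end{equation}

Now hold $W$ fixed. From \eqref{eq:kakset} we get
\begin{equation}\label{eq:Z0}
\Pp_W(Z\ne\emptyset)\lessapprox\gamma^{-l}|F_W^{(\delta)}|.
\end{equation}
To estimate $|Z'|$, let $\zeta\ge0$ be a smooth radial function on $W$ with integral one, supported in the unit ball, and let $\zeta_t=t^{-l}\zeta(\cdot/t)$. Split $\one_{F_W}=f_0+f_1$, where $f_0=\one_{F_W}*\zeta_{\Delta/2}$. Since $h\one_{F_W}\lesssim\mu_{W,2\delta}$, we have $hf_0\lesssim\mu_{W,\Delta}$. So for $x\in H_V'$,
\[
X_ef_0(x)\lesssim h^{-1}\mu_{V,\Delta}(x)\le\gamma/L^2.
\]
For small $\delta$ this forces $X_ef_1\gtrsim\gamma/L$ on $Z'$. The Fourier transform of $X_ef_1$ is the restriction of $\widehat{f_1}$ to $V$. Averaging over $e$, we find
\[
\E_W\|X_ef_1\|_{L^2(V)}^2=C\int_W|\widehat{\one_{F_W}}(\xi)|^2\,\frac{|1-\widehat\zeta(\Delta\xi/2)|^2}{|\xi|}\,d\xi\lesssim\Delta|F_W|.
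\]
Hence
\begin{equation}\label{eq:Z1}
\E_W|Z'|\lessapprox\Delta\gamma^{-2}|F_W^{(\delta)}|.
\end{equation}

By H\"older's inequality, $\E|Z'|^\tau\le\Pp(Z\ne\emptyset)^{1-\tau}(\E|Z'|)^\tau$. Combine this with \eqref{eq:HZ}--\eqref{eq:Z1} and \eqref{eq:Fsmall}. In both cases the quantity to be estimated is
\[
\lessapprox(\Delta/\delta)^\tau\,\gamma^{-l(1-\tau)-2\tau}\,h^{-q}\,r^{(q-1)(s-l)+\tau}.
\]
The exponent of $r$ is nonnegative by \eqref{eq:adm}, and $r\le2\gamma$, so we may replace $r$ by $\gamma$. Since $h^{-q}=\lambda^{-q}\gamma^q$, the total exponent of $\gamma$ is
\[
-l(1-\tau)-2\tau+q+(q-1)(s-l)+\tau=\chi .\qedhere
\]
\end{proof}

\subsection{Frequency pieces}

Fix a smooth $\phi\ge0$ on $\R^n$ with integral one, supported in the unit ball, and let $\phi_t=t^{-n}\phi(\cdot/t)$. For a subspace $P$, let $D_{P,\delta}$ be the density of $\pi_P(\mu*(\phi_{\delta/2}-\phi_\delta))$. It is smooth, and $|D_{P,\delta}|\lesssim\mu_{P,\delta}$. We have $D_{V,\delta}=X_eD_{W,\delta}$ and, in the weak sense,
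\begin{equation}\label{eq:series}
\pi_V\mu=\pi_V(\mu*\phi)+\sum_{\delta=1,1/2,1/4,\dots}D_{V,\delta}.
\end{equation}
The first term is smooth and bounded uniformly in $V$. We use the classical $L^2$ theory in the following form.

\begin{lemma}\label{lem:L2}
Let $P$ be uniformly distributed in $G(n,N)$, where $N<s$, and let $0<\alpha<\min\{1,s-N\}$. Put $D^*_{P,\delta}(y)=\sup_{|y'-y|\le\delta}|D_{P,\delta}(y')|$. Then $\E\|D^*_{P,\delta}\|_2^2\lesssim\delta^\alpha$.
\end{lemma}

\begin{proof}
The function $\psi=\phi_{1/2}-\phi$ has integral zero, so $(1+|\xi|)^{2n}|\widehat\psi(\xi)|^2\lesssim|\xi|^\alpha$. By Sobolev's inequality on balls of radius $\delta$ and Plancherel's theorem,
\[
\|D^*_{P,\delta}\|_2^2\lesssim\int_P(1+\delta|\xi|)^{2n}|\widehat\psi(\delta\xi)|^2|\widehat\mu(\xi)|^2\,d\xi\lesssim\delta^\alpha\int_P|\xi|^\alpha|\widehat\mu(\xi)|^2\,d\xi .
\]
The expectation of the last integral is a constant times $\int_{\R^n}|\xi|^{N+\alpha-n}|\widehat\mu(\xi)|^2d\xi$. This is a multiple of the $(N+\alpha)$-energy of $\mu$ \cite[Chapter 3]{Mat15}, which is bounded since $N+\alpha<s$.
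\end{proof}

\subsection{Case 1: $p<\infty$}

Write $\|f\|_{q,p}=(\E\|f_V\|_p^q)^{1/q}$. We first show that $\|\pi_V\mu\|_{q,p}<\infty$ whenever
\begin{equation}\label{eq:region}
q_-(p)<q\le p,\qquad\theta(q-1)<k-1+\frac qp,\qquad q<k+1+\frac qp\ \text{ if }d<n.
\end{equation}
In this range $q>1$, the pair $(q,\tau)$ with $\tau=q/p$ is admissible, and $\chi=q(s-m/p')-s>0$.

By (a), the pieces $\nu_{r,h}$ with $h\le1$ have total mass at most $2$. There are $O(L^2)$ other pairs $(r,h)$. On $H_V\setminus H_V'$ we have $\|\nu_{r,h}\|\le2L^2\mu_{V,\Delta}$. Hence, on the bounded set which supports $\mu_{V,\delta}$,
\[
\mu_{V,\delta}\lesssim1+L^4\mu_{V,\Delta}+\sum_{r,h,\lambda}\lambda\one_{H_V'},
\]
where the sum has $O(L^3)$ terms. Let $N(\delta)=\|\mu_{V,\delta}\|_{q,p}$. Since $\|\lambda\one_{H'_V}\|_{q,p}^q=\lambda^q\,\E|H_V'|^\tau$ and $\lambda/h\le2$, estimate \eqref{eq:heavy1} gives
\[
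N(\delta)\lessapprox N(\Delta)+\Delta/\delta .
\]
The number $\kappa=\limsup_{\delta\to0}\log N(\delta)/\log(1/\delta)$ is at most $m$. Taking $\Delta\approx\delta^{1-\varepsilon}$, we see that $\kappa\le\max\{(1-\varepsilon)\kappa,\varepsilon\}$ for every $\varepsilon\in(0,1)$. So $\kappa\le0$, and therefore
\begin{equation}\label{eq:noloss}
\|D_{V,\delta}\|_{q,p}\lesssim N(\delta)\lessapprox1 .
\end{equation}

To remove the loss, define $(\tilde p,\tilde q)$ by
\[
\Big(\frac1p,\frac1q\Big)=(1-\eta)\Big(\frac1{\tilde p},\frac1{\tilde q}\Big)+\eta\Big(\frac12,\frac12\Big).
\]
For small $\eta>0$ this pair still satisfies \eqref{eq:region}; note that the relation $q\le p$ is preserved. By H\"older's inequality, \eqref{eq:noloss} for $(\tilde p,\tilde q)$, and Lemma \ref{lem:L2} with $N=m$,
\[
\|D_{V,\delta}\|_{q,p}\le\|D_{V,\delta}\|_{\tilde q,\tilde p}^{1-\eta}\|D_{V,\delta}\|_{2,2}^\eta\lessapprox\delta^{\alpha\eta/2}.
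\]
So \eqref{eq:series} converges absolutely in the mixed norm, as claimed.

Now assume the hypothesis of Theorem \ref{thm:main}(i). We are free to increase $q$ towards $q_+(p)$. If $q_+(p)\le p$, take $q\in(q_-(p),q_+(p))$. Then \eqref{eq:region} holds, by the first and third entries of \eqref{eq:qpm}.

If $q_+(p)>p$, take $q\in(p,q_+(p))$ and put $p_1=1+q/p'>p$. The first two entries of \eqref{eq:qpm} show that the pair $(p_1,p_1)$ satisfies \eqref{eq:region}. Interpolation between $L^1$ and $L^{p_1}$ gives $\|\pi_V\mu\|_p^q\lesssim\|\pi_V\mu\|_{p_1}^{p_1}$, and the right side has finite expectation. In this subcase only $\tau=1$ occurs, so \eqref{eq:kakeya} is not needed.

\subsection{Case 2: $p=\infty$}

The hypothesis $q_+(\infty)>q_-(\infty)$ forces $s>l$. Indeed, $q_+(\infty)=1$ for $s<l$, while $q_+(\infty)=2\le q_-(\infty)$ for $s=l$. Fix any $q\in(q_-(\infty),q_+(\infty))$. Then $(q,0)$ is admissible and $\chi>0$.

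Since $\lambda/h\le2$, estimate \eqref{eq:heavy0} remains true with any $\chi'\in[0,\min\{\chi,q-1\}]$ in place of $\chi$. Summing over $\lambda$ gives
\begin{equation}\label{eq:supmom}
\E\sup_{x\in V}\|\nu_{r,h}^{V,x}\|^{q-\chi'}\lessapprox h^{-\chi'}.
\end{equation}
Taking $\chi'=0$, and using (a) for the pieces with $h\le1$, we obtain
\begin{equation}\label{eq:supq}
\E\|D_{V,\delta}\|_\infty^q\lesssim\E\|\mu_{V,\delta}\|_\infty^q\lessapprox1 .
\end{equation}

It remains to gain a power of $\delta$ in the first moment. Fix $0<\alpha<\min\{1,s-l\}$ and put $\eta=\alpha/(8l)$. Write $\nu=\nu'+\nu''$, where $\nu'$ is the sum of the pieces with $h\le\delta^{-\eta}$. By \eqref{eq:supmom} with some $\chi'>0$, and by (a) and \eqref{eq:energy},
\begin{equation}\label{eq:split}
\E\sup_{x\in V}\|\nu''\|\lessapprox\delta^{\eta\chi'/q},\qquad\sup_{x\in V}\E_V\int g_{\nu'}^2\lesssim L\delta^{-2\eta}.
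\end{equation}

Let $B_W=\{y\in W:|D_{W,\delta}(y)|>\delta^{\alpha/4}\}$ and $\Theta=\sup_{x\in V}X_e\one_{B_W}(x)$. Lemma \ref{lem:L2} with $N=l$ gives $\E|B_W^{(\delta)}|\lesssim\delta^{\alpha/2}$. So $\E\Theta\lessapprox\delta^{\alpha/(2l)}$, by \eqref{eq:kakset}.

For every $e$, the number $D_{V,\delta}(x)$ is the integral of $D_{W,\delta}(x+te)$ over a bounded range of $t$. Outside $B_W$ the integrand is at most $\delta^{\alpha/4}$ in absolute value. Inside $B_W$ we use
\[
|D_{W,\delta}(x+te)|\lesssim\mu_{W,\delta}(x+te)\le g_{\nu'}(t)+g_{\nu''}(t).
\]
The Cauchy--Schwarz inequality now gives
\[
|D_{V,\delta}(x)|\lesssim\delta^{\alpha/4}+\|\nu''\|+\Theta^{1/2}\Big(\int g_{\nu'}^2\Big)^{1/2}.
\]
Apply $\E_V$ and Cauchy--Schwarz once more, then take the supremum over $x$, and finally average over $V$. By \eqref{eq:split},
\[
\E\|D_{V,\delta}\|_\infty\lessapprox\delta^{\alpha/4}+\delta^{\eta\chi'/q}+\delta^{\alpha/(4l)-\eta}.
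\]
Thus $\E\|D_{V,\delta}\|_\infty\lesssim\delta^c$ for some $c>0$.

By H\"older's inequality and \eqref{eq:supq}, the norms $\|D_{V,\delta}\|_{q_1,\infty}$ decay geometrically for every $q_1\in[1,q)$. Hence \eqref{eq:series} converges uniformly for almost every $V$, and $\E\|\pi_V\mu\|_\infty^{q_1}<\infty$. As $q$ can be taken arbitrarily close to $q_+(\infty)$, this is the required bound.

Finally, for almost every $V$ we have $\sum_\delta\delta^{-c/2}\|D_{V,\delta}\|_\infty<\infty$, and trivially $\|\nabla D_{V,\delta}\|_\infty\lesssim\delta^{-l}$. So \eqref{eq:series} converges in a H\"older norm with a small positive exponent. This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
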